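\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\U}{\mathcal U}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{A Structurally Stable Ergodic Phase of Floquet Quantum Circuits\\
in Two and Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dual-unitary circuits are provably chaotic, but dual unitarity is a fine-tuned
condition, and it has been an open problem whether their ergodic behaviour
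survives when the condition is broken. We prove that it does on $\Z^D$, for
every $D\ge2$ and every local dimension $d\ge2$. We exhibit a non-empty open set
of gates such that any circuit built from them, clean or disordered, periodic in
time or not, is exponentially mixing. No average over gates is taken. For qubits
the set contains almost every brickwork unit cell of interacting dual-unitary
gates. In these circuits almost every product state relaxes exponentially fast
to infinite temperature. In the Floquet case there are no conserved local
charges, and the Heisenberg evolution has countable Lebesgue spectrum. We also
treat unbounded quenched disorder. For every sufficiently large fixed $d$, the
nearest-neighbour Floquet circuit with independent Haar gates thermalises, and
its Heisenberg evolution almost surely has purely absolutely continuous
spectrum. The proofs rest on the growth of the outermost facet of a spreading
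operator. They do not cover $D=1$, or the ramp of the full spectral form factor.
\end{abstract}

\section{Introduction: Structural stability of many-body quantum chaos}

A generic periodically driven system of interacting quantum spins is expected to
be ergodic. Its correlations should decay, its local observables should relax to
their infinite-temperature values, and its quasienergies should repel like those
of a random matrix. The numerical evidence goes back at least to \cite{P99}.
Proofs at fixed local dimension became possible with \emph{dual-unitary}
circuits, whose gates are unitary in space as well as in time. Bertini, Kos and
Prosen computed their correlation functions \cite{BKP19} and showed that their
spectral form factor agrees with random matrix theory \cite{BKP18,BKP21}. The
construction has been carried over to two dimensions \cite{SMF,MSAM} and
embedded in static Hamiltonians \cite{Ipp}; see \cite{BCP} for a review.

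These models are meant to represent generic chaotic systems, yet they occupy a
set of gates of positive codimension. In classical mechanics the corresponding
gap is closed by structural stability: a small perturbation of a cat map is
still chaotic. The quantum question was raised in \cite{KBP}, where a formula
for the perturbed correlations was proved for dilute perturbations of
noise-averaged circuits. In \cite{RKPB} it was formulated as the \emph{structural
stability hypothesis}, and the stability of the form factor was reduced to two
assumptions that were tested numerically. Both works concern chains. Other
results on relaxation use gates redrawn at every time step \cite{NVH}, the limit
of infinite local dimension \cite{CDC}, the Clifford structure \cite{KR}, or
infinite-time averages in a finite volume \cite{PC}. To our knowledge, mixing
has not been proved for any open set of Floquet circuits on $\Z^D$.

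Here we prove it for $D\ge2$. We attach two numbers to a gate. The first
vanishes for dual-unitary brickworks, and the second is generically less than
one. If the first is small enough in terms of the second, then the weight of an
evolved operator on strings of bounded size decays exponentially
(Theorem~\ref{th:main}). This gives exponential mixing, thermalisation of almost
all product states and quantum ergodicity. It applies to all small perturbations
of the gates of \cite{BKP21}, placed on $\Z^D$, under an explicit non-degeneracy
condition. Theorem~\ref{th:random} allows arbitrarily weak links and arbitrarily
large rare regions. It covers the Haar-random Floquet circuit, the
$D$-dimensional version of the model of \cite{CDC}, at fixed large $d$.

The mechanism is as follows. In a dual-unitary circuit, an operator front that
is moving outwards never turns back \cite{BKP19,CL}. A perturbation lets it turn
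with a small amplitude at each step, and on a chain it eventually does
\cite{RMC}. For $D\ge2$ the front is a facet, and it turns only if all its sites
turn at once. We show that the facet grows, so that turning after $s$ outward
steps has an amplitude exponentially small in $s$. The bound holds in operator
norm. It therefore survives interference, and the sum over all histories of the
front converges.

The closest earlier ideas are in \cite{NVH,FRTPM}. Nahum, Vijay and Haah related
facets of operator fronts to directed percolation in circuits that are random in
time. Farshi, Richter, Toniolo, Pal and Masanes observed that quenched disorder
is effectively annealed on the light cone. They used percolation to prove that,
in random Floquet Clifford circuits on $\Z^2$, an operator grows at light speed
with positive probability. Such statements concern the part of an operator that
stays on the light cone. Mixing requires control of the rest, which meets the
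same gates again and again. We also borrow contour and restart arguments from
oriented percolation \cite{Dur}, and the language of incoming and outgoing waves
from Lax--Phillips theory \cite{LP}.

Section~\ref{sec:basic} fixes the setting. The results are stated in
Sec.~\ref{sec:main} and proved in Sec.~\ref{sec:proofs}.
Section~\ref{sec:disc} describes what remains open.

\section{Basic concepts}\label{sec:basic}

\subsection{Quantum circuits on $\Z^D$}

Each site of $\Z^D$, $D\ge2$, carries a qudit $\mathbb C^d$, $d\ge2$. The sign
$\equiv$ denotes congruence modulo~2. Layer $t=0,1,\dots$ of the circuit is a
product $\mathbb G_t$ of unitary gates $G_{t,Q}$. They act on the cubes
$Q=x+\{0,1\}^D$ for which every coordinate of $x$ is $\equiv t$. Observables
evolve by
\begin{equation}
\W_t a=\mathbb G_t^\dagger a\,\mathbb G_t,\qquad a(t)=\W_{t-1}\cdots\W_0\,a .
\end{equation}
The circuit is \emph{Floquet} if $G_{t+2,Q}=G_{t,Q}$. Its Floquet operator is
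then $\mathbb U=\mathbb G_0\mathbb G_1$, which acts on observables as
$\U=\W_1\W_0$.

A cube gate is a \emph{brickwork} if
\begin{equation}\label{eq:brick}
G=G^{(1)}G^{(2)}\cdots G^{(D)},
\end{equation}
where $G^{(k)}$ is a product of two-site gates on the edges of the cube parallel
to the $k$-th axis. This gives the usual nearest-neighbour circuit, in which
each bond is used once per period.

\subsection{The space of operators}

Let $\tau$ be the normalised trace. Let $\K$ be the completion of the local
operators for the scalar product $\langle a,b\rangle=\tau(a^\dagger b)$, with
norm $\|\cdot\|$, and let $\K_0$ be its traceless subspace. The space $\K$ is the
tensor product of the single-site operator spaces, with the identity as
reference vector. Each $\W_t$ is unitary on $\K$ and preserves $\K_0$. We have
$\K=\bigoplus_S\K_S$, where $S\subset\Z^D$ is finite and $\K_S$ is spanned by
products of traceless operators, one on each site of $S$. Functions of the
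support $S$ are regarded as diagonal operators on $\K$. The first of these is
the \emph{size} $N=|S|$.

For a set $O$ of sites, $E_O$ is the projector onto $S\cap O=\emptyset$, that is,
the normalised partial trace over $O$. On its range we call $O$ \emph{empty}.

We shall often use the following \emph{tensor rule}. Suppose that contractions
$1\oplus M_k$ act on disjoint sets of sites, fix the identity, and map traceless
operators to traceless operators. Split the domain of their tensor product
according to the set $\Sigma$ of non-empty factors. Then different sectors have
orthogonal images, and the norm on the sector $\Sigma$ is
$\prod_{k\in\Sigma}\|M_k\|$.

\subsection{Two parameters of a gate}

In the cube $\{0,1\}^D$ let $F_i=\{x_1=i\}$ and $F_{ij}=\{x_1=i,\,x_2=j\}$, and
write $\bar\imath=1-i$. For subsets $I,O$ of the cube define
\[
\nu_G(I,O)=\max\{\|E_O(G^\dagger aG)\|:\ \supp a\subset I,\ \tau(a)=0,\ \|a\|=1\}.
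\]
This is the largest amplitude for a non-trivial input on $I$ to leave $O$ empty.
Set
\begin{equation}
\eps(G)=\max_{i,j}\bigl\{\nu_G(F_i,F_{\bar\imath}),\
\nu_G(F_{ij},F_{\bar\imath\bar\jmath})\bigr\},\qquad
\kappa(G)=\max_{i,j}\nu_G(F_i,F_{\bar\imath j}).
\end{equation}
Both numbers lie in $[0,1]$, and both are 2-Lipschitz in $G$ for the operator
norm.

For a two-site gate $U$ let $\varrho(U)$ be the larger of $\nu_U(\{1\},\{2\})$
and $\nu_U(\{2\},\{1\})$. The equation $\varrho(U)=0$ is the condition of dual
unitarity \cite{BKP19}. We shall see that $\eps(G)=0$ for a dual-unitary
brickwork.

\subsection{The front of an operator}

For $n\ge1$ define the \emph{column}
$\Lambda_n=\{x:\ x_1=n\text{ or }x_1=1-n\}$ and its \emph{rows}
$\Lambda_{n,y}=\Lambda_n\cap\{x_2=y\}$. The cubes that meet both $\Lambda_n$ and
$\Lambda_{n+1}$ form \emph{wall} $n$, and those inside $\Lambda_1$ form wall $0$.
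Layer $t$ consists of the walls $n\equiv t$. The circuit is thus a brickwork on a
half-line of columns.

The \emph{front} $X$ of a non-empty support $S$ is the largest $n$ with
$S\cap\Lambda_n\ne\emptyset$. The \emph{facet} is $S\cap\Lambda_X$, and $Y$ is
the number of rows that it meets, so that $1\le Y\le N$. Let $P_n$ be the
projector onto $X=n$, let $\Pi_n=P_1+\dots+P_n$, and put $P_0=\Pi_0=0$.

At time $t$ a front is \emph{advancing} if $X\equiv t$, and \emph{receding}
otherwise. For $n\equiv t$ the map $\W_t$ commutes with $P_n+P_{n+1}$. Hence
$\W_t=B_t+R_t+T_t+Z_t$ on $\K_0$, where
\begin{equation}
\begin{aligned}
B_t&=\sum_{n\equiv t}P_{n+1}\W_tP_n, & R_t&=\sum_{n\equiv t}P_n\W_tP_n,\\
T_t&=\sum_{n\equiv t}P_{n+1}\W_tP_{n+1},\qquad & Z_t&=\sum_{n\equiv t}P_n\W_tP_{n+1}.
\end{aligned}
\end{equation}
These four contractions describe a front that keeps advancing, is reflected,
turns outwards, and keeps receding. We write $B_t^{(s)}=B_{t+s-1}\cdots B_t$,
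with $B_t^{(0)}=1$.

On $\Ran P_n$, $n\equiv t$, the reflection has the form
\begin{equation}\label{eq:R}
R_t=\mathcal V\otimes\bigotimes_{Q\in\text{wall }n}(1\oplus c_Q),\qquad
\|c_Q\|\le\eps(G_{t,Q}).
\end{equation}
Here $\mathcal V$ is the unitary formed by the walls $<n$ of the layer, and $c_Q$
acts on the traceless operators on $Q\cap\Lambda_n$. So $R_t$ is block diagonal
in the non-empty set $\Sigma$ of cubes of wall $n$ that meet the facet. Since
$Y\le2|\Sigma|$,
\begin{equation}\label{eq:SigmaY}
x^{|\Sigma|}\le x\,\theta^{-2}\,\theta^{Y}\qquad
\text{whenever }0<\theta\le1\text{ and }0\le x\le\theta^2 .
\end{equation}

\section{Statement of the main results}\label{sec:main}

\subsection{Exponential mixing for an open set of circuits}

Fix $\kappa_0<1$. Throughout the paper we use the constants
\begin{equation}\label{eq:const}
p=12^{-4},\qquad\theta=\sqrt{p/2},\qquad\lambda=2^{-1/(4\ell)},
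\end{equation}
where $\ell\ge2$ is an integer with $\ell\kappa_0^\ell\le\theta/2$. The basic
estimate says that a facet which has advanced for a long time is unlikely to be
small. We state it for random gates, which include deterministic gates as a
special case.

\begin{lemma}\label{lem:facet}
Suppose that the gates on distinct cubes are independent and satisfy
$\E\,\kappa(G)^2\le\kappa_0^2$ and $\E\,\eps(G)^2\le\eps_0^2$, where
$4\ell^2\eps_0\le\theta$. Let $n\equiv t$, and let $\psi\in\Ran P_n$ depend at
most on the gates in the walls $<n$. Then for all $s\ge0$
\[
\E\,\|\theta^YB_t^{(s)}\psi\|^2\le(4\lambda^{4s})^2\;\E\,\|\psi\|^2 .
\]
\end{lemma}

Summing over the histories of the front gives the first main result.

\begin{theorem}\label{th:main}
There are $\eps_0>0$ and $C<\infty$, depending only on $\kappa_0$, with the
following property. Suppose that every gate of a circuit satisfies
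\begin{equation}\label{eq:crit}
\kappa(G)\le\kappa_0,\qquad\eps(G)\le\eps_0 .
\end{equation}
Then for every traceless $a$ supported in the slab $1-r\le x_1\le r$, and all
$0\le k\le t$,
\begin{equation}\label{eq:main}
\|\theta^N a(t)\|\le C\lambda^{t-2r}\|a\|,\qquad
\|\one[X\le t-k]\,a(t)\|\le C\lambda^{k-2r}\|a\| .
\end{equation}
\end{theorem}

The gates may depend on position and time in any way. The first inequality says
that, up to an exponentially small error, all of $a(t)$ lies on strings whose
size is at least a constant times $t$. The second says that the front moves at
exactly the speed of light, as it does at the dual-unitary point.

\begin{corollary}\label{cor:erg}
Assume \eqref{eq:crit}.
\begin{itemize}
\item[(i)] \emph{Exponential mixing.} For local $a$ in the slab of
Theorem~\ref{th:main}, and local $b$ located anywhere,
\[
|\tau(b\,a(t))-\tau(b)\tau(a)|\le C\,\theta^{-|\supp b|}\,\lambda^{t-2r}\,\|a\|\,\|b\|.
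\]
\item[(ii)] \emph{Thermalisation.} There is $\gamma=\gamma(\kappa_0)>0$ such
that, for almost every product state $\phi$ (with independent, uniformly
distributed factors) and every local $a$,
\[
\langle\phi|a(t)|\phi\rangle=\tau(a)+O(e^{-\gamma t}).
\]
\item[(iii)] \emph{Spectrum.} For a Floquet circuit, $\U$ on $\K_0$ is a
bilateral shift of countably infinite multiplicity. In particular, all these
evolutions are unitarily equivalent.
\item[(iv)] \emph{Finite volume.} Consider a Floquet circuit on the torus
$(\Z/2L\Z)^D$, with Hilbert space of dimension $\mathcal N$, and a set
$A\subset\{1-r,\dots,r\}^D$. For $a$ supported in $A$ and any orthonormal
eigenbasis $\{|j\rangle\}$ of $\mathbb U$,
\[
\frac1{\mathcal N}\sum_j|\langle j|a|j\rangle-\tau(a)|^2\le\frac{C_a}{L},
\]
where $C_a$ depends only on $a$, $r$ and $\kappa_0$. The partial spectral form
factor
$K_A(k)=d^{|A|}\mathcal N^{-1}\tr[(\tr_A\mathbb U^k)^\dagger\tr_A\mathbb U^k]$
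satisfies
\[
|K_A(k)-1|\le C(d^2/\theta)^{|A|}\lambda^{2k-2r}\qquad\text{for }0<2k\le L-r .
\]
\end{itemize}
\end{corollary}

The quantity $K_A$ is that of \cite{Joshi}, normalised so that its value for the
circular unitary ensemble tends to $1$ as $\mathcal N\to\infty$. Part (i) also
excludes conserved extensive charges $\mathcal Q=\sum_xq_x$ with traceless
densities of bounded norm and range. Indeed
$\tau(\mathcal Q\,a(t))=O(t^D\lambda^t)$ for each local $a$, so conservation
forces $\tau(\mathcal Qa)=0$.

\subsection{Unbounded quenched disorder}

With unbounded disorder, condition \eqref{eq:crit} fails at a positive density
of cubes, and the front may be trapped for arbitrarily long times. It is enough
that the condition holds on average.

\begin{theorem}\label{th:random}
There is $\eps_0>0$, depending only on $\kappa_0$, with the following property.
Consider a Floquet circuit whose gates on distinct cubes are independent and
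satisfy
\begin{equation}\label{eq:critrandom}
\E\,\kappa(G)^2\le\kappa_0^2,\qquad
\E\,\frac{\eps(G)^2}{(1-\eps(G))^8}\le\eps_0^2 .
\end{equation}
Then, almost surely, $\U$ has purely absolutely continuous spectrum on $\K_0$,
and $\|\theta^Na(t)\|\to0$ as $t\to\infty$ for every $a\in\K_0$.
\end{theorem}

Almost every such circuit is therefore mixing. It has no non-trivial integral of
motion in $\K$, however slowly its tails decay, and so it is not many-body
localised.

\subsection{Dual-unitary gates and Haar gates}

The dual-unitary gates studied in \cite{BKP21} are
\begin{equation}\label{eq:DU}
U=(u_1\otimes u_2)\,\mathsf S\,e^{iJs_3\otimes s_3}\,(u_3\otimes u_4).
\end{equation}
Here $u_j\in{\rm U}(d)$, $\mathsf S$ is the swap, and $s_3$ is the diagonal spin
matrix with eigenvalues $-\frac{d-1}2,\dots,\frac{d-1}2$. For $d=2$ every
dual-unitary gate has this form \cite{BKP19}. We call $U$ \emph{fully
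interacting} if $e^{iJs_3}$ has $d$ distinct eigenvalues. For qubits this
excludes only the gates that are a swap up to single-site unitaries.

Consider a brickwork \eqref{eq:brick} in which $G^{(1)}$ and $G^{(2)}$ are made
of gates \eqref{eq:DU}. For a site $x$ of the cube, let $J_x$ be the coupling of
the gate of $G^{(1)}$ at $x$. Let $g_x$ be the product of the right single-site
factor of that gate at $x$ and the left single-site factor of the gate of
$G^{(2)}$ at $x$. The non-degeneracy condition is
\begin{equation}\label{eq:nondeg}
\text{for every $x$, the matrix }g_x^\dagger e^{iJ_xs_3}g_x
\text{ has no zero entry.}
\end{equation}

\begin{lemma}\label{lem:DU}
Let $G$ be a brickwork, and let $\varrho$ be the largest value of $\varrho(U)$
among the two-site gates of $G^{(1)}$ and $G^{(2)}$.
\begin{itemize}
\item[(a)] We have $1-\eps(G)^2\ge(1-\varrho^2)^2$.
\item[(b)] If these two-site gates have the form \eqref{eq:DU}, are fully
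interacting and satisfy \eqref{eq:nondeg}, then $\eps(G)=0$ and $\kappa(G)<1$.
For fully interacting gates, \eqref{eq:nondeg} holds for almost all $(g_x)$.
\end{itemize}
\end{lemma}

For example, for qubits one may put
$\mathsf Se^{iJs_3\otimes s_3}(e^{i\vartheta s_1}\otimes e^{i\vartheta s_1})$ on
every bond, with $s_1=\sigma^x/2$ and any $J,\vartheta\in(0,\pi)$. Some condition
like \eqref{eq:nondeg} is needed, since at $\vartheta=0$ the magnetisation is
conserved.

\begin{corollary}[Structural stability]\label{cor:DU}
Take a brickwork Floquet circuit with finitely many distinct two-site gates.
Suppose that those along the first two axes have the form \eqref{eq:DU} and are
fully interacting.
\begin{itemize}
\item[(a)] If \eqref{eq:nondeg} holds, there is $\delta>0$ such that
Theorem~\ref{th:main} and Corollary~\ref{cor:erg} apply to every circuit whose
cube gates are within $\delta$ of the given ones in operator norm.
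\item[(b)] Without assuming \eqref{eq:nondeg}, multiply each two-site gate on
the left by independent quenched single-site unitaries, drawn from a fixed
density on ${\rm SU}(d)$ as in \cite{BKP21}. There is $\delta>0$ such that
Theorem~\ref{th:random} applies after any non-random time-periodic change of the
underlying two-site gates by at most $\delta$.
\end{itemize}
\end{corollary}

A gate need not be close to a dual-unitary one in operator norm in order to
satisfy \eqref{eq:crit}. At large $d$, typical gates satisfy it.

\begin{lemma}\label{lem:Haar}
Fix $D$, and let $G$ be a brickwork of independent Haar-distributed two-site
gates. Then both expectations in \eqref{eq:critrandom} tend to $0$ as
$d\to\infty$.
\end{lemma}

\begin{corollary}\label{cor:Haar}
Fix $D\ge2$ and consider brickwork Floquet circuits.
\begin{itemize}
\item[(a)] Draw the two-site gates of one even and one odd cube independently
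from the Haar measure, and repeat them periodically in space. Then
Theorem~\ref{th:main} and Corollary~\ref{cor:erg} apply with probability tending
to $1$ as $d\to\infty$.
\item[(b)] Put an independent Haar gate on every bond. There is $d_0$ such that
Theorem~\ref{th:random} applies for each $d\ge d_0$. Moreover, for every fixed
pure product initial state and every finite set $A$, the reduced state
$\rho_A(t)$ satisfies $\E\,\|\rho_A(t)-d^{-|A|}\one\|_1\to0$ as $t\to\infty$.
\end{itemize}
\end{corollary}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma \ref{lem:facet}}

Condition on the walls $<n$, so that $\psi$ is fixed. For a random operator $M$
put $\|M\|_*=\|\E\,M^\dagger M\|^{1/2}$. This is the supremum of
$(\E\|M\phi\|^2)^{1/2}$ over non-random unit vectors $\phi$. It is a norm, it is
submultiplicative for independent factors, and it is unchanged by tensoring with
an identity.

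\step{Step 1: The facet is a planar network.}
In the product $\W_{t+s-1}\cdots\W_t$, call wall $n+k$ of layer $t+k$ a
\emph{leading} wall. The walls beyond it meet only empty sites and can be
dropped. The remaining walls of that layer act on columns $\le n+k-1$, so they
commute with it and with all later leading walls. Hence
\[
B_t^{(s)}\psi=P_{n+s}\W_{t+s-1}\cdots\W_t\psi=\mathcal V'P_{n+s}\mathcal F\psi,
\]
where $\mathcal F$ is the ordered product of the leading walls and $\mathcal V'$
is a unitary on the columns $<n+s$. We must therefore bound
$\E\|\theta^YP_{n+s}\mathcal F\psi\|^2$. No cube occurs twice in $\mathcal F$, so
its gates are independent.

Split wall $m$ into \emph{vertices} $(m,y)$, $y\equiv m$. The vertex $(m,y)$
consists of the cubes with $x_2\in\{y,y+1\}$. Its inputs are the rows
$u=\Lambda_{m,y}$ and $v=\Lambda_{m,y+1}$. Its outputs are the rows
$u'=\Lambda_{m+1,y+1}$ and $v'=\Lambda_{m+1,y}$. The output rows are empty before
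the vertex acts, and the input rows are never touched afterwards. The vertex is
thus an isometry $\J$ from its inputs to its outputs and two spectator rows. It
maps the identity to the identity. In the coordinates $i=(m+y)/2$,
$j=(m-y)/2$ the vertices form a square lattice. The $u$-lines run from $(i,j)$
to $(i+1,j)$, and the $v$-lines run from $(i,j)$ to $(i,j+1)$.

Write $e_U$ for the projector onto all rows in $U$ being empty, and
$\bar e_U=1-e_U$. The definitions of $\eps$ and $\kappa$, and the tensor rule,
give
\begin{equation}\label{eq:rules}
\|e_{u'}\J\bar e_{uv}\|_*\le\kappa_0,\qquad
\|e_{u'v'}\J\bar e_{uv}\|_*\le\eps_0,\qquad
\|e_{u'}\J\bar e_ue_v\|_*\le\eps_0 .
\end{equation}
The same bounds hold with $u$ and $v$ exchanged.

\step{Step 2: Blocks.}
Consider an $\ell\times\ell$ block of vertices. It is an isometry $\mathbf J$
with two input bundles $U,V$ and two output bundles $U',V'$, each of $\ell$ rows.
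We claim that
\begin{equation}\label{eq:block}
\|e_{U'}\mathbf J\,\bar e_{UV}\|_*\le\ell(\kappa_0^\ell+2\ell\eps_0)\le\theta,
\end{equation}
and likewise for $V'$.

First take a single $v$-line, $\mathcal T=\J_\ell\cdots\J_1$, where $\J_k$ has
inputs $u_k,v_{k-1}$ and outputs $u_k',v_k$. For the moment let $U,U'$ be the
$u$-inputs and $u$-outputs of this line. Split $e_{U'}\mathcal T\bar e_{v_0}$
according to the first $k<\ell$ for which $v_k$ is empty. Each such term contains
the factor $e_{u_k'v_k}\J_k\bar e_{v_{k-1}}$ and has norm at most $\eps_0$. The
term with no such $k$ is $\prod_k(e_{u_k'}\J_k\bar e_{v_{k-1}})$ and has norm at
most $\kappa_0^\ell$. Next split $e_{U'}\mathcal Te_{v_0}\bar e_U$ according to
the first non-empty $u_k$. The vertices before $\J_k$ then have empty inputs, so
$v_{k-1}$ is empty, and the third bound in \eqref{eq:rules} gives $\eps_0$.
Finally, empty inputs give empty outputs. Altogether
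\[
e_{U'}\mathcal T=\mathcal Te_Ue_{v_0}+\Delta,\qquad
\|\Delta\|_*\le\kappa_0^\ell+2\ell\eps_0 .
\]
Apply this to the $\ell$ $v$-lines of the block, from the last to the first. It
shows that $e_{U'}\mathbf J$ differs from $\mathbf Je_{UV}$ by at most
$\ell(\kappa_0^\ell+2\ell\eps_0)$, which proves \eqref{eq:block}.

Call a block \emph{active} on $\Ran\bar e_{UV}$. Say that it \emph{fails} on the
range of $\pi=1-\bar e_{U'}\bar e_{V'}$. Since $\pi\le e_{U'}+e_{V'}$, the
compression $A$ of $\E\,\mathbf J^\dagger\pi\mathbf J$ to the active subspace
satisfies
\begin{equation}\label{eq:A}
0\le A\le2\theta^2=p .
\end{equation}

\step{Step 3: Comparison with percolation.}
Tile the lattice by the blocks
$[\ell I,\ell I+\ell)\times[\ell I',\ell I'+\ell)$. Those with $I+I'=m$ form
\emph{level} $m$ and are labelled by $I$. Block $I$ feeds the blocks $I$ and
$I+1$ of the next level. Let $\mathbf L$ be the product of the blocks of one
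level. Let $\xi$ and $\xi'$ be the finite sets of active blocks in this level and
in the next, viewed as diagonal observables. Define a Markov operator by
\[
(\mathcal Pf)(\xi)=\mathbf E\,f\bigl((\xi\setminus\omega)+\{0,1\}\bigr),
\]
where $\omega$ contains each integer independently with probability $p$. This is
oriented site percolation, with $\omega$ the set of closed sites. We claim that
for bounded $f$ which is decreasing under inclusion,
\begin{equation}\label{eq:dom}
\E\,\mathbf L^\dagger f(\xi')\,\mathbf L\le(\mathcal Pf)(\xi).
\end{equation}

The left side is block diagonal in $\xi$. Indeed, a block is a unitary on its
rows that fixes the identity. So it is active exactly when its outputs and
spectators are not all empty afterwards, and the projector onto this event
commutes with $f(\xi')$. Now fix $\xi$, and let $\Omega\subset\xi$ be the set of
failing blocks. Then $\xi'\supset(\xi\setminus\Omega)+\{0,1\}$. Hence
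$f(\xi')\le F(\Omega):=f((\xi\setminus\Omega)+\{0,1\})$, and $F$ is increasing.
By independence, the left side of \eqref{eq:dom} is at most
\[
\sum_{\Omega\subset\xi}F(\Omega)\bigotimes_{I\in\Omega}A_I
\bigotimes_{I\in\xi\setminus\Omega}(1-A_I).
\]
Replacing one $A_I$ by $p$ adds the tensor product of $p-A_I$ with a positive
operator, because $F$ is increasing. By \eqref{eq:A} this can only increase the
sum. Replacing all of them in turn gives \eqref{eq:dom}.

\step{Step 4: A Lyapunov function.}
Let $\sigma$ be the first time at which the Markov chain $\mathcal P$ is empty,
and put
\[
h(\xi)=\mathbf E_\xi[4^\sigma;\ \sigma<\infty]\in[0,\infty].
\]
Then $h(\emptyset)=1$. For $\xi\ne\emptyset$ we have $h=4\mathcal Ph$ and
$h(\xi)\ge p^{|\xi|}$.

The contour argument shows that $h\le1$ on singletons. Start from $\{0\}$,
suppose $\sigma<\infty$, and draw a unit square at each active site $(I,I')$. The
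outer boundary of their union is a closed lattice path through a fixed corner,
of some length $k\ge2\sigma+2$. There are at most $3^k$ such paths. Half of the
edges of the path are east or north sides of an active square whose neighbour
across that side is inactive. Such a square is closed, so the path determines at
least $k/4$ closed sites. Hence $h(\{0\})\le\sum_{k\ge4}3^k2^kp^{k/4}<1$.

The function $h$ need not be decreasing, so we define
\[
f(\emptyset)=1,\qquad
f(\xi)=\min_{\emptyset\ne\zeta\subset\xi}h(\zeta)\quad(\xi\ne\emptyset).
\]
This $f$ is decreasing and satisfies $p^{|\xi|}\le f\le\min(1,h)$. If $\zeta$
attains the minimum for $\xi$, then
$\mathcal Pf(\xi)\le\mathcal Pf(\zeta)\le\mathcal Ph(\zeta)=f(\xi)/4$. Put
$f_0=f\,\one[\xi\ne\emptyset]$. The operator
$\mathbf L^\dagger f_0(\xi')\mathbf L$ is again block diagonal, and it vanishes
for $\xi=\emptyset$. Since $f_0\le f$, \eqref{eq:dom} gives
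\begin{equation}\label{eq:drift}
\E\,\mathbf L^\dagger f_0(\xi')\,\mathbf L\le\tfrac14f_0(\xi).
\end{equation}

\step{Step 5: Conclusion.}
For $s<\ell$ the lemma is trivial, so let $s\ge\ell$. Translate the coordinates
so that $\mathcal F$ consists of the vertices with $\ell-s\le i+j\le\ell-1$.
Level $m$ lies in $\ell m\le i+j\le\ell m+2\ell-2$. With
$M=\lfloor s/\ell\rfloor-1$, we can therefore apply $\mathcal F$ in three stages:
first its vertices in the levels below $-M$, then the complete levels
$-M,\dots,-1$, and last the triangular part $i+j\le\ell-1$ of each block of level
$0$. The outputs of these triangles partition the rows of $\Lambda_{n+s}$.

By \eqref{eq:rules}, $\|e_{u'v'}\J-\J e_{uv}\|_*\le\eps_0$. Use this at each
vertex of a triangle, going backwards. It shows that an active triangle has all
its outputs empty with amplitude at most $\ell^2\eps_0$ in the norm
$\|\cdot\|_*$. The operator $\theta^{2Y}$ is a product over triangles, so each
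active triangle contributes at most $\ell^4\eps_0^2+\theta^2\le p$ to its mean.
If no triangle is active, $P_{n+s}$ gives zero. The mean of $\theta^{2Y}P_{n+s}$
after the last stage is thus at most the mean of
$p^{|\xi|}\one[\xi\ne\emptyset]\le f_0(\xi)$ before it. Now apply
\eqref{eq:drift} $M$ times and use $f_0\le1$. This gives
\[
\E\|\theta^YP_{n+s}\mathcal F\psi\|^2\le4^{-M}\|\psi\|^2
\le16\cdot4^{-s/\ell}\|\psi\|^2=(4\lambda^{4s})^2\|\psi\|^2,
\]
as required. \qed

\subsection{Proof of Theorem \ref{th:main}}

Choose $\eps_0>0$ with
\begin{equation}\label{eq:eps0}
4\ell^2\eps_0\le\theta,\qquad4\eps_0\theta^{-2}\le\lambda^2(1-\lambda)^2 .
\end{equation}
Split $a(t)=\psi_t^++\psi_t^-$ into its advancing and receding parts. Then
$\psi^+_{t+1}=B_t\psi_t^++T_t\psi_t^-$ and
$\psi^-_{t+1}=R_t\psi_t^++Z_t\psi_t^-$. Iterating the first equation gives, for
$k\le t$,
\begin{equation}\label{eq:duh}
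\psi_t^+=B_k^{(t-k)}\psi_k^++\sum_{j=k}^{t-1}B_{j+1}^{(t-j-1)}T_j\psi_j^- .
\end{equation}
Put
\[
m_t=\|\lambda^{-2X}\psi_t^-\|,\qquad y_t=\|\lambda^{-2X}\theta^Y\psi_t^+\|,\qquad
H=\lambda^{-2r}\|a\|.
\]
The map $B_t$ raises $X$ by one and $Z_t$ lowers it by one, while $R_t$ and $T_t$
preserve it. In particular, they keep different values of $X$ orthogonal.
Lemma~\ref{lem:facet} and \eqref{eq:duh} with $k=0$ give the first inequality
below, and \eqref{eq:R} and \eqref{eq:SigmaY} give the second:
\[
y_t\le4\lambda^{2t}H+4\sum_{j=0}^{t-1}\lambda^{2(t-j-1)}m_j,\qquad
m_{t+1}\le\lambda^2m_t+\eps_0\theta^{-2}y_t .
\]
We have $m_0\le H$. If $m_j\le H\lambda^j$ for all $j\le t$, then
$y_t\le4H\lambda^{t-1}/(1-\lambda)$, and by \eqref{eq:eps0}
\[
m_{t+1}\le H\lambda^{t+2}+H\lambda^{t+1}(1-\lambda)=H\lambda^{t+1}.
\]
By induction, these bounds on $m_t$ and $y_t$ hold for all $t$. Since $N\ge Y$,
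we have $\|\theta^Na(t)\|\le m_t+y_t$, which is the first part of
\eqref{eq:main}. The first term in \eqref{eq:duh} has $X>t-k$. Hence
$\|\one[X\le t-k]a(t)\|\le\sum_{j=k}^tm_j$, which gives the second part. \qed

\subsection{Proof of Corollary \ref{cor:erg}}

We may assume that $a$ is traceless.

(i) We have
$|\langle b^\dagger,a(t)\rangle|\le\|\theta^{-N}b^\dagger\|\,\|\theta^Na(t)\|$,
and $N\le|\supp b|$ on $b^\dagger$.

(ii) For a uniform unit vector $\chi\in\mathbb C^d$,
\[
\E\,\overline{\langle\chi|b|\chi\rangle}\langle\chi|b'|\chi\rangle
=\frac{\tr b^\dagger\tr b'+\tr(b^\dagger b')}{d(d+1)} .
\]
Take the product over sites, and define $\alpha\in(0,1)$ by
$\theta^{2\alpha}=1/3$. H\"older's inequality gives
\begin{equation}\label{eq:product}
\E_\phi|\langle\phi|a(t)|\phi\rangle|^2=\|(d+1)^{-N/2}a(t)\|^2
\le\|\theta^Na(t)\|^{2\alpha}\|a\|^{2-2\alpha}.
\end{equation}
So $\sum_t\lambda^{-\alpha t}|\langle\phi|a(t)|\phi\rangle|^2$ has finite mean
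and is almost surely finite. Apply this to a countable basis of the traceless
local operators.

(iii) By (i), the spectral measure of each local $a$ has summable Fourier
coefficients. The spectrum is therefore absolutely continuous. For
$\psi\in\Ran P_2$ we have $\W_sB_0^{(s)}\psi-B_0^{(s+1)}\psi=R_sB_0^{(s)}\psi$.
By Lemma~\ref{lem:facet}, \eqref{eq:R}, \eqref{eq:SigmaY} and \eqref{eq:eps0},
\[
\sum_{s\ge0}\|R_sB_0^{(s)}P_2\|\le\frac{4\eps_0\theta^{-2}}{1-\lambda^4}<1 .
\]
Hence $\Omega_+=\lim_k\U^{-k}B_0^{(2k)}$ exists on $\Ran P_2$, and it is
injective because it differs from the inclusion by less than one in norm. For
$j\ge1$,
\[
\langle\Omega_+\psi',\U^j\Omega_+\psi\rangle
=\lim_k\langle B_0^{(2k)}\psi',B_0^{(2k+2j)}\psi\rangle=0,
\]
since the two fronts differ. So $\U$ has an infinite-dimensional wandering
subspace. Its spectral multiplicity is then infinite almost everywhere on the
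circle, and it is countable because $\K$ is separable.

(iv) For $t\le L-r$, the operator $a(t)$ is the same as in the periodically
extended circuit on $\Z^D$, so (i) applies. Let $T=\lfloor(L-r)/2\rfloor+1$ and
$\bar a=T^{-1}\sum_{k<T}a(2k)$. Then
$\langle j|a|j\rangle=\langle j|\bar a|j\rangle$. The average in the statement is
thus at most $\|\bar a\|^2$, which is $O(1/T)$ by (i). Next let $\{b\}$ be an
orthonormal basis of the operators on $A$ that contains the identity. From
$\sum_bb^\dagger Ob=d^{|A|}\,\one_A\otimes\tr_AO$ we get
\begin{equation}\label{eq:pSFF}
K_A(k)=\sum_b\langle b,b(2k)\rangle .
\end{equation}
The identity contributes $1$, and (i) bounds the other $d^{2|A|}-1$ terms. \qed

\subsection{Proof of Theorem \ref{th:random}}

The operator norm of $R_t$ may now equal one. We therefore follow the first
arrival of the front at each wall, when the gates of that wall have not yet been
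used. Condition \eqref{eq:critrandom} implies the moment hypotheses of
Lemma~\ref{lem:facet}. We take $4\ell^2\eps_0\le\theta$ and
$2\eps_0\le\theta^2$, and impose one more bound on $\eps_0$ in Step~3.

\step{Step 1: Absorbing walls.}
A \emph{signal at wall $n$} is a sequence $(x_t)_{t\ge0}$ in $\Ran P_n$ that
vanishes unless $t\equiv n$. Write $\|x\|_2^2=\sum_t\|x_t\|^2$. Given an input
signal $\iota$, \emph{system $n$} is the following evolution in $\Ran\Pi_n$, with
output signal $o$:
\begin{equation}
\phi_{t+1}=\W_t(\phi_t-o_t)+\iota_t,\qquad o_t=\one[t\equiv n]\,P_n\phi_t .
\end{equation}
It involves only the walls $<n$. For $t\equiv n$, the vector $\W_t(\phi_t-o_t)$
lies in $\Ran\Pi_{n-1}$ and is orthogonal to $\iota_t$. Hence
\begin{equation}\label{eq:cons}
\|\phi_{t+1}\|^2=\|\phi_t\|^2-\|o_t\|^2+\|\iota_t\|^2 .
\end{equation}
For $\phi_0=0$ this shows that $\|\phi_t\|\le\|\iota\|_2$ and that
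$\mathcal S_n:\iota\mapsto o$ is a contraction. The output at time $t$ depends
only on inputs at earlier times.

\step{Step 2: Moving the absorbing wall.}
Fix a non-random $a\in\Ran\Pi_r$. For $n\ge r$, let $\psi^n$ and $o^n$ be the
state and the output of system $n$ with initial value $a$ and no input. Then
$\|o^n\|_2\le\|a\|$, and $\psi_t^n=a(t)$ when $n\ge r+t$. On signals define
$(\mathsf Rx)_t=R_tx_t$ and $(\mathsf Bx)_{t+1}=B_tx_t$.

At times $t\equiv n$ the vector $\psi_t^{n+1}$ lies in $\Ran\Pi_n$. Its component
$x_t=P_n\psi_t^{n+1}$ evolves into $R_tx_t+B_tx_t$, and the second term is
absorbed at the next step. Thus $\Pi_n\psi^{n+1}$ solves system $n$ with initial
value $a$, output $x$ and input $\iota^n:=\mathsf Rx$. By linearity
$x=o^n+\mathcal S_n\iota^n$. Therefore
\begin{gather}
\iota^n=\sum_{k\ge0}(\mathsf R\mathcal S_n)^k\,\mathsf R\,o^n,\qquad
o^{n+1}=\mathsf Bo^n+\chi^{n+1},\qquad
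\chi^{n+1}:=\mathsf B\mathcal S_n\iota^n,\label{eq:rec}\\
\psi_t^{n+1}=\psi_t^n+\varphi_t^n+o_t^{n+1}.\label{eq:diff}
\end{gather}
Here $\varphi^n$ is the state of system $n$ with initial value $0$ and input
$\iota^n$. The series in \eqref{eq:rec} has finitely many non-zero terms at each
time. It is controlled by the next lemma, which is proved in
Sec.~\ref{sec:weak}.

\begin{lemma}\label{lem:weak}
There is an absolute constant $M_0$ such that
$\E\|\iota^n\|_2^2\le(M_0\eps_0)^2\,\E\|\theta^Yo^n\|_2^2$.
\end{lemma}

\step{Step 3: Summability.}
Put $\chi^r=o^r$, so that $o^n=\sum_{m=r}^n\mathsf B^{n-m}\chi^m$. The signal
$\chi^m$ depends only on the walls $<m$, and
$\|\chi^{m+1}\|_2\le\|\iota^m\|_2$. By Lemmas~\ref{lem:facet}
and~\ref{lem:weak}, the finite numbers $z_n=(\E\|\theta^Yo^n\|_2^2)^{1/2}$ obey
\[
z_n\le4\lambda^{4(n-r)}\|a\|+4M_0\eps_0\sum_{m=r}^{n-1}\lambda^{4(n-1-m)}z_m .
\]
Take $8M_0\eps_0\le1-\lambda^4$. Summing over $r\le n\le n_0$ gives
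$\sum_{n\le n_0}z_n\le8\|a\|/(1-\lambda^4)$ for every $n_0$. Hence, almost
surely,
\begin{equation}\label{eq:summ}
\sum_{n\ge r}\bigl(\|\iota^n\|_2+\|\theta^Yo^n\|_2\bigr)<\infty .
\end{equation}

\step{Step 4: Everything is absorbed.}
Call system $n$ \emph{stable} if every solution without input, started at any
time, tends to $0$. In a stable system, a solution with square-summable input
also tends to $0$. To see this, split the input into a finite part and a small
tail, and use \eqref{eq:cons}.

We show that all the systems are almost surely stable. System $1$ empties in two
steps. Suppose that system $n$ is almost surely stable, and fix
$a\in\Ran\Pi_n$. By Lemma~\ref{lem:weak}, $\|\iota^n\|_2<\infty$ almost surely.
So all three terms on the right of \eqref{eq:diff} tend to $0$. The same
argument applies for any starting time. Since the evolution is contractive, the
conclusion extends from a countable dense set to all initial values in
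$\Ran\Pi_n$. Every solution of system $n+1$ enters $\Ran\Pi_n$ within two steps,
so system $n+1$ is almost surely stable.

\step{Step 5: Conclusion.}
Summing \eqref{eq:diff} over $n$ gives
\[
\|\theta^Na(t)\|\le\|\psi_t^r\|
+\sum_{n\ge r}\bigl(\|\varphi_t^n\|+\|\theta^Yo_t^{n+1}\|\bigr).
\]
Each term tends to $0$ by Step~4, and the series is dominated by
\eqref{eq:summ}. Thus $\|\theta^Na(t)\|\to0$ almost surely.

Now let $\hat x(\omega)=\sum_te^{-i\omega t}x_t$, defined in $L^2[0,2\pi]$.
Polarise \eqref{eq:cons} for the two solutions $\psi_t^n$ and $\psi_{t+2k}^n$,
and use stability. For $k\ge0$ and $n\ge r+2k$ this gives
\begin{equation}\label{eq:spec}
\langle a,\U^ka\rangle=\sum_t\langle o_t^n,o_{t+2k}^n\rangle
=\int_0^{2\pi}e^{2ik\omega}\,\|\hat o^n(\omega)\|^2\,\frac{d\omega}{2\pi}.
\end{equation}
By periodicity, $\mathsf B$ acts on the signals at a given wall as a fixed
contraction followed by a time shift. Hence
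$\|\hat o^n(\omega)\|\le g(\omega):=\sum_{m\ge r}\|\hat\chi^m(\omega)\|$, and
$g\in L^2$ by \eqref{eq:summ}. Any weak limit point of the measures in
\eqref{eq:spec} is bounded by $g^2\,d\omega/2\pi$. Its image under
$\omega\mapsto e^{2i\omega}$ is the spectral measure of $a$, which is therefore
absolutely continuous.

Both conclusions hold almost surely for a countable dense set of $a$, and they
extend to $\K_0$ by continuity. \qed

\subsection{Proof of Lemma \ref{lem:weak}}\label{sec:weak}

Condition on the walls $<n$. This fixes $o=o^n$, $\mathcal S=\mathcal S_n$ and the
unitary $\mathcal V$ in \eqref{eq:R}. We bound the $k$-th term of the series in
\eqref{eq:rec}. Put $\eta=(k+4)^{-1/2}$, and call a gate of wall $n$ \emph{weak}
if $\eps(G)>1-\eta$. By \eqref{eq:critrandom} and Markov's inequality, a gate is
weak with probability at most
\[
w:=4\eps_0^2\eta^8\le\min(\eps_0^2,\eta/2).
\]
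Sample the wall as follows. First draw each gate conditioned on not being weak.
Let $\tilde\eps_Q$ be its value of $\eps$, and let $\tilde{\mathsf R}$ be the
resulting reflection. Then mark each cube independently, with the probability
that its gate is weak, and redraw the marked gates conditioned on being weak.
This produces $\mathsf R$ with the correct law, and $\tilde{\mathsf R}$ is
independent of the marks. Since $\tilde\eps_Q\le1-\eta$ and
$\E\tilde\eps_Q^2\le\eps_0^2$,
\begin{equation}\label{eq:tilde}
\|\tilde{\mathsf R}\|\le1-\eta,\qquad
\E\|\tilde{\mathsf R}o\|_2^2\le\|\eps_0^{|\Sigma|}o\|_2^2 .
\end{equation}

The difference $\Delta=\mathsf R-\tilde{\mathsf R}$ is block diagonal in
$\Sigma$. Its block $\Delta_\Sigma$ vanishes unless $\Sigma$ contains a marked
cube. Its norm is at most twice the product of $\tilde\eps_Q$ over the unmarked
cubes of $\Sigma$. Let $\E'$ be the average with the first draw held fixed. A
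union bound over the marked cube gives
\[
\E'\|\Delta_\Sigma\|^2\le4w\sum_{Q\in\Sigma}\ \prod_{Q'\in\Sigma\setminus\{Q\}}
(w+\tilde\eps_{Q'}^2).
\]
Each factor is at most $1-\eta/2$ and has mean at most $2\eps_0^2$. Using
$mx^{m-1}\le(1-x)^{-1}$ for $0\le x<1$, and $m\le2^{m-1}$, we obtain
\begin{equation}\label{eq:Delta}
\E'\|\Delta_\Sigma\|^2\le8w/\eta\le32\eta^7,\qquad
\E\|\Delta_\Sigma\|^2\le4\eta^8(2\eps_0)^{2|\Sigma|}.
\end{equation}
Now telescope from the right:
\[
(\mathsf R\mathcal S)^k\mathsf R
=(\tilde{\mathsf R}\mathcal S)^k\tilde{\mathsf R}+(\mathsf R\mathcal S)^k\Delta
+\sum_{j=1}^k(\mathsf R\mathcal S)^{k-j}\,\Delta\,
\mathcal S(\tilde{\mathsf R}\mathcal S)^{j-1}\tilde{\mathsf R}.
\]
The factors to the left of $\Delta$ are contractions. Those to its right depend
only on the first draw. So \eqref{eq:tilde} and \eqref{eq:Delta} give
\[
\bigl(\E\|(\mathsf R\mathcal S)^k\mathsf Ro\|_2^2\bigr)^{1/2}
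\le\bigl[(1-\eta)^k+2\eta^4+6\eta^{5/2}\bigr]\,\|(2\eps_0)^{|\Sigma|}o\|_2 .
\]
With $\eta=(k+4)^{-1/2}$, the bracket is summable over $k$. Finally,
\eqref{eq:SigmaY} gives
$\|(2\eps_0)^{|\Sigma|}o\|_2\le2\eps_0\theta^{-2}\|\theta^Yo\|_2$. \qed

\subsection{Proof of Lemma \ref{lem:DU} and Corollary \ref{cor:DU}}

Conjugation by $G^{(k)}$ commutes with $E_{F_i}$ for $k\ge2$, and with
$E_{F_{ij}}$ for $k\ge3$. We may therefore take $G=G^{(1)}G^{(2)}$.

(a) The tensor rule gives $\nu_G(F_i,F_{\bar\imath})\le\varrho$. Now let $a$ be a
traceless unit vector on $F_{ij}$. After $G^{(1)}$, the set
$F_{\bar\imath\bar\jmath}$ is still empty. The component $b$ on which
$F_{\bar\imath j}$ is non-empty has $\|b\|^2\ge1-\varrho^2$. On the other
component the whole face $F_{\bar\imath}$ is empty and remains so. After
$G^{(2)}$, a fraction at least $1-\varrho^2$ of the weight of $b$ has
$F_{\bar\imath\bar\jmath}$ non-empty. This proves (a).

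(b) The gates \eqref{eq:DU} are dual-unitary, so $\eps(G)=0$ by (a). The gate $G$
is a tensor product of gates on squares, so by the tensor rule it suffices to
treat $D=2$. Single-site unitaries at either end of $G$ do not change $\kappa$,
and we drop them.

Suppose $\kappa(G)=1$. Then there is a traceless $a\ne0$ on one face such that
$G^\dagger aG$ commutes with all operators on a site $y$ of the opposite face
$\{x,y\}$. Let $a'$ be $a$ swapped to $\{x,y\}$. Let
$V=\mathsf Se^{iJ's_3\otimes s_3}$ be the interaction of $G^{(2)}$ on $\{x,y\}$,
and put $g=g_x\otimes g_y$. The interactions of $G^{(1)}$ turn $a$ into an
operator that is block diagonal in the eigenbasis of $s_3$ on the original face.
Its blocks are $z^\dagger a'z$, where
\[
z=e^{imJ_xs_3}\otimes e^{im'J_ys_3}
\]
and $m,m'$ run over the eigenvalues of $s_3$. Hence $a'$ commutes with
$zgV(\one\otimes b)V^\dagger g^\dagger z^\dagger$ for all $b$, $m$ and $m'$. The
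operators $V(\one\otimes b)V^\dagger$ include $s_3\otimes\one$ and
$s_+\otimes e^{iJ's_3}$, where $s_+$ is the raising operator.

Take $s_3\otimes\one$ and two consecutive values of $m$. We get two matrices on
$x$ with simple spectra, whose eigenbases have the overlap matrix
$g_x^\dagger e^{iJ_xs_3}g_x$. By \eqref{eq:nondeg}, the products of their
spectral projectors span all matrices on $x$. So $a'$ acts on $y$ only. Now take
$s_+\otimes e^{iJ's_3}$ and two consecutive values of $m'$. Then $a'$ commutes
with the second tensor factors. Since $e^{iJ's_3}$ has simple spectrum, the same
argument shows that $a'$ is a scalar. This contradicts the choice of $a$.

Each entry of $g^\dagger e^{iJs_3}g$ is a real-analytic function of $g$ on the
connected group ${\rm U}(d)$. The diagonal entries are non-zero at $g=\one$. An
off-diagonal entry cannot vanish identically, because $e^{iJs_3}$ is not a
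scalar. So \eqref{eq:nondeg} fails only on a null set, and the lemma is proved.

In Corollary~\ref{cor:DU}(a) there are finitely many distinct cube gates, each
with $\eps=0$ and $\kappa<1$. In (b) each $g_x$ has a density, up to a phase
which does not affect \eqref{eq:nondeg}. So $\eps(G)=0$ and $\kappa(G)<1$ almost
surely, and $\E\kappa(G)^2<1$ for each of the finitely many laws that occur. In
both cases choose $\kappa_0<1$ with room to spare, and then choose $\delta$ by
the Lipschitz continuity of $\eps$ and $\kappa$. \qed

\subsection{Proof of Lemma \ref{lem:Haar} and Corollary \ref{cor:Haar}}

We use two standard facts about a Haar unitary $U\in{\rm U}(n)$. Write
$|\sigma,\pi|$ for the least number of transpositions with product
$\sigma^{-1}\pi$, and $|\sigma|=|\sigma,{\rm id}|$.
\begin{itemize}
\item \emph{Weingarten formula} \cite{CS}. With $S_k$ permuting the tensor
factors,
\[
\E\,U^{\dagger\otimes k}OU^{\otimes k}
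=\sum_{\sigma,\pi\in S_k}{\rm Wg}(\sigma^{-1}\pi)\tr(O\sigma^{-1})\,\pi .
\]
For fixed $k$ and $n\to\infty$, ${\rm Wg}(\sigma)=O(n^{-k-|\sigma|})$ and
${\rm Wg}({\rm id})=n^{-k}(1+O(n^{-2}))$.
\item \emph{Concentration} \cite{MM}. If a real function $F$ is
$\mathcal L$-Lipschitz for the unnormalised Hilbert--Schmidt norm, then
$\mathbb P(|F-\E F|>s)\le2e^{-cns^2/\mathcal L^2}$, with an absolute constant
$c>0$.
\end{itemize}

\step{Step 1: The parameter $\kappa$.}
By the tensor rule and symmetry, it suffices to bound $\nu=\nu_G(F_0,F_{11})$
for $D=2$. The gate of $G^{(2)}$ on $F_0$ does not affect $\nu$, so three
independent gates remain. Let $M_{ba}=\tau(b\,G^\dagger aG)$. Here $a$ and $b$ run
over Hermitian orthonormal bases of the operators on $F_0$ and on the three sites
outside $F_{11}$, respectively. The identity gives a singular value $1$, so
$\tr(M^TM)^3\ge1+\nu^6$.

On one site, $\sum_aa\otimes a$ is $d$ times the swap. Hence
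\[
\tr(M^TM)^3=d^{-9}\tr\bigl[\hat\beta\,G^{\dagger\otimes6}\hat\alpha\,G^{\otimes6}\bigr].
\]
The operator $\hat\alpha$ permutes the six copies by $\alpha=(12)(34)(56)$ on the
two sites of $F_0$. The operator $\hat\beta$ permutes them by
$\beta=(23)(45)(61)$ on the three sites outside $F_{11}$. Apply the Weingarten
formula with $n=d^2$. Use the permutations $(\sigma_j,\pi_j)$, $j=0,1$, for the
gates of $G^{(1)}$, and $(\sigma,\pi)$ for the third gate. Each of the ten wires
gives $d^6$, divided by $d$ to the distance between the permutations at its ends.
Each term is therefore $O(d^{15-\mathcal C})$, where
\[
\mathcal C=\sum_{j=0,1}\Bigl(|\sigma_j,\alpha|+|\sigma_j|+2|\sigma_j,\pi_j|
+|\pi_j,\beta|+|\pi_j,\sigma|\Bigr)+2|\sigma,\pi|+|\pi,\beta|+|\pi| .
\]
The term in which all the permutations are trivial equals $1+O(d^{-4})$. Put
$\Phi(\zeta)=|\zeta,\alpha|+|\zeta,\beta|+|\zeta|$. The triangle inequality gives
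\[
\mathcal C\ge\sum_{j=0,1}\bigl(\Phi(\sigma_j)+|\sigma_j,\pi_j|+|\pi_j,\sigma|\bigr)
+2|\sigma,\pi|+3 .
\]
We have $\Phi({\rm id})=6$, and we claim that $\Phi(\zeta)\ge7$ for
$\zeta\ne{\rm id}$. The permutation $\alpha^{-1}\beta$ consists of one 3-cycle on
the odd numbers and one on the even numbers. So $|\zeta,\alpha|+|\zeta,\beta|$ is
even and at least $4$. If it is at least $6$, the claim follows. If it is $4$,
then $\zeta$ lies on a geodesic from $\alpha$ to $\beta$, and each cycle of
$\alpha^{-1}\zeta$ is contained in a cycle of $\alpha^{-1}\beta$. Then $\zeta$
exchanges odd and even numbers, has no fixed point, and has $|\zeta|\ge3$.

Thus $\mathcal C\ge16$ for every other term, and $\E\nu^6=O(1/d)$. In particular
$\E\kappa(G)^2\to0$.

\step{Step 2: The typical size of $\varrho(U)$.}
The number $\nu_U(\{1\},\{2\})$ is the maximum of $F(U)=\tau(b\,U^\dagger aU)$
over Hermitian traceless unit vectors $a,b$ on site $1$. Site $2$ is treated in
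the same way. We have $\E F=0$. Since $\|a\|_\infty\le\sqrt d$, the function $F$
is $2/\sqrt d$-Lipschitz. A union bound over $\frac14$-nets, of size at most
$9^{d^2}$, gives
\[
\mathbb P(\varrho(U)>s)\le4\cdot81^{d^2}e^{-c'd^3s^2}.
\]
Hence $\E\varrho(U)^2=O(1/d)$, and $\mathbb P(\varrho(U)>\frac12)\le e^{-d^2}$ for
large $d$.

\step{Step 3: Weak links.}
We show that for large $d$
\begin{equation}\label{eq:small}
\mathbb P(\varrho(U)>1-\eta)\le\eta^d\qquad\text{for all }0<\eta\le\tfrac12 .
\end{equation}
For $\eta\ge d^{-5}$ this follows from Step~2. Let $\eta<d^{-5}$, and take a
$\sqrt\eta$-net of Hermitian traceless unit vectors on one site. It can be chosen
with at most $(9/\eta)^{d^2}$ pairs of points. If $\varrho(U)>1-\eta$, then on one
of the two sites some pair $a,b$ from the net has
$\|U^\dagger aU-b\|\le4\sqrt\eta$. Equivalently,
$\|aU-Ub\|_{\rm HS}^2\le x:=16d^2\eta$.

Fix such a pair, viewed as operators on two sites. The extreme eigenvalues of $a$
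differ by at least $2$, and each has multiplicity at least $d$. One of them is at
distance at least $1$ from at least half of the eigenvalues of $b$. So there are
fixed projectors $P$ of rank $d$, and $P'$ of rank at least $d^2/2$, with
$\|PUP'\|_{\rm HS}\le\|aU-Ub\|_{\rm HS}$.

Let $v_1,\dots,v_d$ be an orthonormal basis of $\Ran P$, and reveal the vectors
$U^\dagger v_k$ one at a time. Each is uniform on the unit sphere of a subspace
of some dimension $n'\le d^2$. This subspace meets $\Ran P'$ in dimension at least
$d^2/2-d\ge m:=\lceil d^2/4\rceil$. The squared length of the projection of a
uniform unit vector onto $m$ dimensions is distributed as the $m$-th smallest of
$n'-1$ independent uniform variables on $[0,1]$. So it is at most $x$ with
probability at most $\binom{n'-1}{m}x^m\le(16x)^{d^2/4}$. Therefore
\[
\mathbb P(\varrho(U)>1-\eta)\le2\,(9/\eta)^{d^2}\,(256\,d^2\eta)^{d^3/4}.
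\]
For large $d$ we have $256\,d^2\eta\le\sqrt\eta$, and \eqref{eq:small} follows.

Splitting the range of $1-\varrho(U)$ dyadically now gives
\[
\E\,\frac{\varrho(U)^2}{(1-\varrho(U))^{16}}
\le2^{16}\,\E\varrho(U)^2+\sum_{k\ge1}2^{16(k+1)}2^{-kd}\longrightarrow0 .
\]
By Lemma~\ref{lem:DU}(a), $\eps(G)^2\le2\varrho^2$ and
$1-\eps(G)\ge(1-\varrho)^2/2$, where $\varrho$ is a maximum over $2^D$ gates. This
proves Lemma~\ref{lem:Haar}.

\step{Step 4: The corollary.}
Take $\kappa_0=1/2$. Part (a) follows from Markov's inequality, and the first
claim of (b) is immediate. The law of the circuit in (b) is invariant under
conjugation by products of single-site unitaries. Hence
$\E\|\rho_A(t)-d^{-|A|}\one\|_1$ is the same for all pure product states, and we
may average over them. It tends to $0$ by \eqref{eq:product},
Theorem~\ref{th:random} and dominated convergence. \qed

\section{Discussion of the results and open problems}\label{sec:disc}

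\subsection{Chains}

The stability problem of \cite{KBP,RKPB} was posed for $D=1$, and there it
remains open. On a chain the facet cannot grow, so Lemma~\ref{lem:facet} has no
analogue. The weight on the light cone decays as soon as dual unitarity is
generically broken \cite{RMC}, in contrast with the second bound in
\eqref{eq:main}. A proof for chains would have to exhibit cancellations between
histories of the front. Here we could simply add their norms.

\subsection{The full spectral form factor}

When $A$ is the whole torus, \eqref{eq:pSFF} equals $|\tr\mathbb U^k|^2$, whose
average is the form factor of \cite{BKP21}. Corollary~\ref{cor:erg}(iv) controls
the part of this sum that comes from a small set $A$. The ramp is expected to
come from strings that fill the torus and have no front. Our method says nothing
about them, and we do not prove the ramp away from the dual-unitary point.

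\subsection{Other perturbations and initial states}

The stability proved here concerns arbitrary changes of the gates within a fixed
circuit geometry, as in \cite{KBP,RKPB}. Perturbations that widen the light cone,
such as additional layers, are not covered. We have not tried to optimise
$\eps_0$ or $d_0$, and the values given by the proof are very conservative.

The words ``almost every'' in Corollary~\ref{cor:erg}(ii) cannot be replaced by
``every''. For $D=2$, each gate in Lemma~\ref{lem:DU}(b) maps some product state
to a product state: assign a different site to each of the four interactions, and
let that site carry an eigenvector of $s_3$ when the interaction acts. Single-site
rotations at the two ends of the gate, which change neither $\eps$ nor $\kappa$,
then make $|0000\rangle$ invariant. It would be interesting to know whether all
product states thermalise for almost all translation-invariant circuits that
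satisfy \eqref{eq:crit}.

\end{document}
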